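\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\LL{\mathbb{L}}
\def\A{\mathbb{A}}
\def\V{\mathfrak{V}}
\def\En{\mathcal{E}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}

\begin{document}
\title{The solid phase of the planar dislocation gas\\
and Laplacian roughening\\ from a multiresolution energy decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
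\maketitle

\begin{abstract}
We prove the existence of the solid phase predicted by the
Kosterlitz--Thouless--Halperin--Nelson--Young theory of two-dimensional melting.
For the planar gas of dislocations with any reduced Young modulus above the
predicted threshold $16\pi$, and a large enough core energy, we show that
dislocations (1) do not screen stress (2) preserve long-range orientational order
(3) reduce positional correlations by at most a small power of the distance.
We also prove that Nelson's Laplacian roughening model, the integer-valued
membrane model in the plane, has a roughening transition. At high temperature its
covariance agrees with that of the real-valued model up to an exponentially small
relative error. The proof splits the elastic energy into the subbands associated
with a hierarchy of nested measurements (the gamblet decomposition). A correlation
inequality then converts the energy of each subband into an independent random
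deletion of the sites on which defects are allowed.
\end{abstract}

\section{Introduction}

\subsection{The stability of a planar crystal against dislocations}

At positive temperature a planar crystal contains a positive density of
dislocations. The theory of Kosterlitz and Thouless \cite{KT}, Halperin and Nelson
\cite{NH} and Young \cite{Young} (KTHNY) predicts that a stiff enough crystal
nevertheless remains solid, because its dislocations are bound into neutral groups.
The theory is built on the following model. Let $\LL=\Z e_1+\Z e_2$ be the square
or the triangular lattice, with $|e_1|=|e_2|=1$, and let $\Lambda\subset\LL$ be
finite. A configuration is a family of Burgers vectors $b_x\in\LL$, $x\in\Lambda$,
with $\sum_x b_x=0$. Its probability is proportional to $e^{-H(b)}$, where
\begin{equation}\label{eq:gas}
H(b)=J\sum_{x}|b_x|^2+\frac K2\int_{\R^2}|\hat\rho(\xi)|^2\,
\frac{|\xi\times\hat b(\xi)|^2}{|\xi|^4}\,\frac{d\xi}{(2\pi)^2},
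\qquad \hat b(\xi)=\sum_x b_xe^{-i\xi\cdot x}.
\end{equation}
Here $K$ is the Young modulus and $J$ the core energy, both divided by the
temperature. The function $\rho$ is a smooth probability density supported in the
unit disc, which describes the core. Two opposite unit dislocations at distance $r$
have elastic energy $\frac{K}{4\pi}\ln r+\mathcal{O}(1)$. The prediction is that
for $K>16\pi$ and large $J$ the system keeps a positive effective modulus,
long-range orientational order and algebraic positional order.

Nelson \cite{Nelson} introduced a dual description of melting, the Laplacian
roughening model (see \cite{Strandburg} for a review). It is the law on functions
$\varphi:\LL\to\Z$ vanishing outside $\Lambda$ with weight
\begin{equation}\label{eq:rough}
\exp\Big(-\frac\beta2\sum_{x\in\LL}(\Delta_\LL\varphi(x))^2\Big),
\end{equation}
where $\Delta_\LL$ is the nearest-neighbour Laplacian. With real values this is the
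Gaussian membrane model (see e.g.\ \cite{Schweiger}). Its covariance is
$G_\Lambda/\beta$, where $G_\Lambda$ is the inverse of the $\Lambda\times\Lambda$
block of $\Delta_\LL^2$. The solid corresponds to a phase, expected at small
$\beta$, in which the integer-valued surface fluctuates like the real-valued one,
so that even its slope is delocalized.

To our knowledge neither prediction has been proved before. This paper proves both.
For \eqref{eq:gas} we show (Theorem \ref{thm:solid}) that for every $K>16\pi$, all
large $J$ and all $h:\LL\to\R^2$,
\begin{equation}\label{eq:intro1}
\E\Big[\Big(\sum_x b_x\cdot h(x)\Big)^2\Big]\le Ce^{-2J}
\sum_{x\in\LL}\sum_{i=1,2}|h(x+e_i)-h(x)|^2
\end{equation}
with $C$ independent of $\Lambda$ and $J$. This gives the absence of screening and
orientational order, and a version for circle-valued $h$ gives algebraic positional
order. The estimate \eqref{eq:intro1} is false for every $K\le16\pi$. For
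\eqref{eq:rough} we show (Theorem \ref{thm:rough}) that for small $\beta$, on every
convex domain and for every $f\in\R^\Lambda$,
\begin{equation}\label{eq:intro2}
(1-e^{-c/\beta})\,\frac{f\cdot G_\Lambda f}{2\beta}\le
\ln\E\big[e^{f\cdot\varphi}\big]\le\frac{f\cdot G_\Lambda f}{2\beta}.
\end{equation}
These results concern linear elasticity with defects, which is the setting of the
KTHNY theory. We do not treat particle systems, the hexatic phase or the behaviour
at the transition.

\subsection{Outline of the paper}

The main difficulty is that the interaction in \eqref{eq:gas} acts on all scales and
is degenerate: it only sees the curl of $b$. A closed wall of dislocations (a grain
boundary) can have energy proportional to its length, whereas the Coulomb energy of
its components is quadratic in that length. The model therefore does not reduce, by
comparison, to the scalar Coulomb gas.

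We take from Owhadi's construction of multigrid methods \cite{Owhadi} the following
way of separating scales. One observes a field through nested families of
measurements and assigns to each level the least energy compatible with what is
observed. The minimizers are spanned by so-called gamblets, and their increments
between levels (the subbands) are orthogonal. The energy is thus distributed over
the scales without loss, and the levels can be processed one at a time from fine to
coarse. We apply this to the density of defects. The absence of loss is what allows
us to reach the constant $16\pi$.

Section \ref{sec:alg} is algebraic. It shows that, for a Gaussian measure on a
lattice, an on-site energy $t$ can be exchanged for the deletion of the site with
probability $1-\mathcal{O}(e^{-t})$. Section \ref{sec:energy} shows that the subband
between scales $L$ and $L'$ contains an on-site energy of about
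$\frac K{8\pi}\ln\frac{L'}L$ for the total charge of every isolated cluster of
defects. In Section \ref{sec:multi} we alternate these two steps. The density of
remaining sites at scale $L$ is then about $L^{-K/8\pi}$, which beats the area $L^2$
exactly when $K>16\pi$. The outcome is a single inequality (Theorem \ref{thm:main}),
from which Section \ref{sec:appl} derives the results for both models.

\subsection{On the rigorous theory of transitions driven by defects}

For the scalar Coulomb gas and its dual, the integer-valued free field, the
Kosterlitz--Thouless phase was established by Fr\"ohlich and Spencer \cite{FS}.
Marchetti and Klein \cite{MK} reached the scalar threshold at low activity. These
are the results closest to ours, and \eqref{eq:intro2} is the fourth-order
counterpart of the estimate of \cite{FS}. Renormalization group methods give finer
information in the scalar case \cite{DH,Falco,BPR}. The more recent proofs of
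delocalization \cite{Lammers,AHPS} use planar level sets and nearest-neighbour
ferromagnetic interactions, and \eqref{eq:rough} is not of that type.

For crystals, orientational order has been proved in planar models in which the
admissible defects are restricted a priori \cite{HMR,Aumann}. With unrestricted
dislocations, order at low temperature has been proved in three dimensions by
Bauerschmidt, Conache, Heydenreich, Merkl and Rolles \cite{BCHMR} and by Giuliani
and Theil \cite{GT}. There dislocations are lines, and their core energy grows with
their length. In the plane the core energy of a pair does not depend on its size.

Several ingredients below are borrowed. Theorem \ref{thm:mono} is an instance of
Ginibre's duplication method \cite{Ginibre}. Its first part is in the manner of
\cite{MMP}, and its second part is known from Fr\"ohlich and Park \cite{FP} and
Regev and Stephens-Davidowitz \cite{RSD}. Isolated clusters on rapidly growing
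scales, and test functions flattened around them, come from \cite{FS,MK}.
Comparisons with randomly diluted systems, through Wells' inequality, were used for
the XY model by Dario and Garban \cite{DG}. Gamblets for general operators are
developed in \cite{OS}. What we add is the iteration of Theorem \ref{thm:dilute}
along the subbands, which replaces the expansion into charge densities and the
complex translations of \cite{FS}.

\section{Lattice Gaussians with missing variables}\label{sec:alg}

\subsection{Comparison inequalities}

Let $\Gamma$ be a lattice, $H$ a positive definite quadratic form on its real span
and $g:\Gamma\to\R$ an additive map. We give $n\in\Gamma$ a probability proportional
to $e^{-H(n)}$ and write
\begin{equation}
\Phi_g(\Gamma,H):=\E[\cos g(n)]=\E[e^{ig(n)}].
\end{equation}
This quantity is multiplicative over $H$-orthogonal direct sums. Since the Fourier
transform of a Gaussian is positive, Poisson summation gives $0<\Phi_g\le1$ and
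\begin{equation}\label{eq:shift}
\sum_{n\in\Gamma}e^{-H(n+a)}\le\sum_{n\in\Gamma}e^{-H(n)}
\quad\text{for every $a$ in the real span of }\Gamma .
\end{equation}
An inequality between quadratic forms that holds on $\Gamma$ also holds on its span.

\begin{Theorem}\label{thm:mono}
Let $\Gamma'$ be a subgroup of $\Gamma$. Then
(1) $\E[\cos g(n)\mid n\in y+\Gamma']\le\Phi_g(\Gamma',H)$ for all $y\in\Gamma$, and
(2) $\Phi_g(\Gamma',H')\ge\Phi_g(\Gamma,H)$ for every quadratic form $H'$ such that
$H'\ge H$ on $\Gamma'$.
\end{Theorem}
\begin{proof}
The map $(n,n')\mapsto(u,w)=(n'+n,n'-n)$ is a bijection from
$\Gamma'\times(y+\Gamma')$ onto the pairs of elements of $y+\Gamma'$ lying in the
same coset of $2\Gamma'$. Moreover $H(n)+H(n')=\frac12(H(u)+H(w))$. Hence, for real
$F$ of polynomial growth,
\begin{equation}\label{eq:dup}
\sum_{n\in\Gamma',\,n'\in y+\Gamma'}e^{-H(n)-H(n')}F(u)F(w)
=\sum_{\mathcal C}\Big(\sum_{u\in\mathcal C}e^{-H(u)/2}F(u)\Big)^2\ge0,
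\end{equation}
where $\mathcal C$ runs over the cosets of $2\Gamma'$ in $y+\Gamma'$. Since
$\cos g(n)-\cos g(n')=2\sin\frac{g(u)}2\sin\frac{g(w)}2$, the choice $F=\sin(g/2)$
gives (1). Averaging (1) over the cosets of $\Gamma'$ gives
$\Phi_g(\Gamma,H)\le\Phi_g(\Gamma',H)$.

Next write $H'-H=\sum_j\alpha_j^2$ on $\Gamma'$, with linear forms $\alpha_j$. The
derivative of $\Phi_g(\Gamma',H+t(H'-H))$ in $t$ is
$-\sum_j\Cov(\cos g,\alpha_j^2)$. For independent samples $n,n'$,
\[
-\Cov(\cos g,\alpha_j^2)=\tfrac12\E\big[(\cos g(n)-\cos g(n'))
(\alpha_j(n')^2-\alpha_j(n)^2)\big]=\E[F(u)F(w)]
\]
with $F=\alpha_j\sin(g/2)$. This is nonnegative by \eqref{eq:dup} with $y=0$,
applied to the form $H+t(H'-H)$. This proves (2).
\end{proof}

\subsection{Exchanging energy for random deletion}

Let $\A$ be a Euclidean lattice whose nonzero vectors have norm at least $1$, and let
$C_0:=\sum_{m\in\A}e^{-|m|^2}$. For a finite set $S$ and $n\in\A^S$ write
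$|n|^2=\sum_x|n_x|^2$. For $S'\subset S$ we identify $\A^{S'}$ with the subgroup of
configurations that vanish outside $S'$.

\begin{Theorem}\label{thm:dilute}
Let $H(n)\ge|n|^2$ on $\A^S$, let $T\subset S$, and let $t$ be such that
$p:=C_0e^{-t}\le1$. Let $S'$ be the random set which contains $S\setminus T$ and
contains each point of $T$ independently with probability $p$. Then
\begin{equation}
\Phi_g\Big(\A^S,\;H+t\sum_{x\in T}|n_x|^2\Big)\ge\E\big[\Phi_g(\A^{S'},H)\big].
\end{equation}
\end{Theorem}
\begin{proof}
The points of $T$ can be treated one after the other, with the terms $t|n_x|^2$ not
yet treated included in $H$. So assume $T=\{x\}$. Let
$\Phi^0:=\Phi_g(\A^{S\setminus\{x\}},H)$ and, for $m\in\A$,
\[
Z_m:=\sum_{n:\,n_x=m}e^{-H(n)},\qquad
B_m:=\sum_{n:\,n_x=m}e^{-H(n)}\big(\Phi^0-\cos g(n)\big).
\]
We have $B_0=0$, and $B_m\ge0$ by Theorem \ref{thm:mono}(1). The form
$H(n)-|n_x|^2$ is nonnegative. Completing the square in the variables other than
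$n_x$ and using \eqref{eq:shift} gives $Z_m\le e^{-|m|^2}Z_0$, hence
$\sum_mZ_m\le C_0Z_0$. Therefore
\[
\Phi^0-\Phi_g(\A^S,H+t|n_x|^2)=\frac{\sum_me^{-t|m|^2}B_m}{\sum_me^{-t|m|^2}Z_m}
\le e^{-t}\,\frac{\sum_mB_m}{Z_0}\le p\,\frac{\sum_mB_m}{\sum_mZ_m}.
\]
The last expression equals $p\,(\Phi^0-\Phi_g(\A^S,H))$, which is the claim.
\end{proof}

The law of $S'$ does not depend on $H$. The long range of the interaction will
therefore create no dependence in the random sets of Section \ref{sec:multi}.

\section{The elastic energy seen through nested measurements}\label{sec:energy}

In this section $C$ denotes absolute constants and $B(x,r)$ is a closed disc.

\subsection{Defects and gamblets}

From now on $\A$ is one of the two lattices
\[
\{0\}\times\LL^\perp\quad\text{(dislocations)},\qquad
\Z\times\LL\quad\text{(disclinations and dislocations)},
\]
where $\perp$ is the rotation by a right angle. An element $m=(s,v)$ has norm
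$|m|^2=s^2+|v|^2$. Let $\Omega\subset\R^2$ be bounded and open, and let
$\Lambda\subset\LL\cap\Omega$. A configuration
$n=(s_x,v_x)_{x\in\Lambda}\in\A^\Lambda$ acts on $C^1$ functions by
\begin{equation}
\langle n,f\rangle:=\sum_{x\in\Lambda}\big(s_xf(x)+v_x\cdot\nabla f(x)\big).
\end{equation}
For $z\in\LL$ define the automorphism $\tau_z(s,v):=(s,v+sz)$ of $\A$. A charge $m$
at $x$ and the charge $\tau_{x-y}m$ at $y$ have the same action on affine functions.

For $f\in H^2_0(\Omega)$ write $\|f\|^2:=\int|\nabla^2f|^2=\int(\Delta f)^2$, and
write $(\cdot,\cdot)$ for the associated scalar product.

\begin{Construction}
For $L\in\{1,2,4,\ldots\}$ let $\V_L$ be the space of $C^1$ functions with compact
support in $\Omega$ that are bicubic on each square of the grid $L\Z^2$. Define
\begin{equation}\label{eq:EL}
\En_L(n):=\sup_{f\in\V_L}\Big(\langle n,f\rangle-\frac12\|f\|^2\Big).
\end{equation}
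\end{Construction}

The spaces $\V_L$ are finite dimensional, and $\V_{L'}\subset\V_L$ for $L'\ge L$.
They are our measurement functions. The next statement is the decomposition of
\cite{Owhadi} for the energy space $H^{-2}(\Omega)$, with the norm $\|\cdot\|_*$
dual to $\|\cdot\|$.

\begin{Proposition}\label{prop:gamblet}
Let $(f_i)$ be a basis of $\V_L$, $\Theta_{i,j}:=(f_i,f_j)$ and
$y_i:=\langle n,f_i\rangle$. Define the gamblets
$\psi_i:=\sum_j\Theta^{-1}_{i,j}\Delta^2f_j$. Then
(1) $n^{(L)}:=\sum_iy_i\psi_i$ has the least norm among the $\nu\in H^{-2}(\Omega)$
such that $\nu(f_i)=y_i$ for all $i$,
(2) $\En_L(n)=\frac12y^T\Theta^{-1}y=\frac12\|n^{(L)}\|_*^2$, and
(3) $\En_L(n)=\En_{L'}(n)+\frac12\|n^{(L)}-n^{(L')}\|_*^2$ for $L'\ge L$.
\end{Proposition}
\begin{proof}
Write $\nu=\Delta^2F$ with $F\in H^2_0(\Omega)$, so that $\|\nu\|_*=\|F\|$. The
constraints prescribe the orthogonal projection of $F$ on $\V_L$ to be
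$F_L=\sum_{i,j}y_i\Theta^{-1}_{i,j}f_j$, and $F_L$ is also the maximizer in
\eqref{eq:EL}. This gives (1) and (2). The projection of $F_L$ on $\V_{L'}$ is
$F_{L'}$, which gives (3).
\end{proof}

In particular $\En_L$ is a nonnegative quadratic form in $n$, nonincreasing in $L$.
We will use three standard properties of $C^1$ bicubic (Bogner--Fox--Schmit)
elements \cite{Ciarlet}. The estimates follow by scaling from the unit square.
\begin{itemize}
\item[(a)] Such a function is determined by its nodal data
$f,\nabla f,\partial_1\partial_2f$, which can be chosen freely. On each square it
depends only on the data at the four corners. If those data are bounded by $L^2M$,
$LM$ and $M$ respectively, then $|\nabla^2f|\le CM$ on the square.
\item[(b)] If $w$ is smooth and $Iw$ is the piecewise bicubic function with the same
nodal data, then on each square $|\nabla^2(Iw-w)|\le CL\sup|\nabla^3w|$, the
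supremum being over that square.
\item[(c)] If $f\in\V_L$ and the points $x_i$ are at mutual distances at least
$L/20$, then $\sum_i\|\nabla^2f\|^2_{L^\infty(B(x_i,L))}\le CL^{-2}\|f\|^2$.
\end{itemize}

\subsection{Localization of affine functions}

\begin{Lemma}\label{lem:log}
Let $\mu\ge2$, $B(x_0,4Le^\mu)\subset\Omega$ and $P(x)=\alpha+a\cdot(x-x_0)$. There
is $w\in\V_L$, supported in $B(x_0,4Le^\mu)$ and equal to $P$ on a neighbourhood of
$B(x_0,L)$, such that
\begin{equation}
\|w\|^2\le\frac{4\pi}\mu\Big(1+\frac C{\sqrt\mu}\Big)(\alpha^2+|a|^2).
\end{equation}
\end{Lemma}
\begin{proof}
Assume $\alpha^2+|a|^2=1$. Take the continuous function equal to $1$ for
$t\le\frac12$, equal to $0$ for $t\ge\mu-\frac12$ and linear in between. Let $\zeta$
be its convolution with a fixed smooth probability density supported in
$[-\frac12,\frac12]$. Then $\zeta=1$ for $t\le0$ and $\zeta=0$ for $t\ge\mu$. Its
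first three derivatives are bounded by $C/\mu$, and
\[
\int\zeta'^2\le\frac1{\mu-1},\qquad\int\zeta''^2\le\frac C{\mu^2},\qquad
\int\zeta'\zeta''=0 .
\]
Let $r=|x-x_0|$ and $\eta(x):=\zeta(\ln\frac r{3L})$. We have
$\Delta\eta=\zeta''/r^2$, so $\|\eta\|\le C/\mu$. Also
$\Delta\big(a\cdot(x-x_0)\,\eta\big)=a\cdot(x-x_0)\,(\zeta''+2\zeta')/r^2$, so
\[
\|a\cdot(x-x_0)\,\eta\|^2=\pi|a|^2\int(\zeta''+2\zeta')^2\,dt
\le\frac{4\pi}\mu+\frac C{\mu^2}.
\]
Set $w:=I(P\eta)$. It is supported in $B(x_0,3Le^\mu+\sqrt2L)$. The squares that
meet $B(x_0,L)$ lie in $B(x_0,3L)$, where $\eta=1$, so $w=P$ on them. Finally
$\nabla^3(P\eta)$ vanishes for $r<3L$ and is bounded by $C/(\mu r^2)$ elsewhere. By
(b),
\[
\|w-P\eta\|^2\le \frac{CL^2}{\mu^2}\int_{r\ge L}\frac{dx}{r^4}\le\frac C{\mu^2}.
\]
Hence $\|w\|\le\sqrt{4\pi/\mu}+C/\mu$.
\end{proof}

\subsection{The energy of isolated clusters in a subband}

\begin{Definition}\label{def:cluster}
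Let $L$ and $L'>20L$ be powers of two and let $S\subset\Lambda$. A nonempty set
$c\subset S$ is an $(L,L')$-cluster of $S$ if
\[
\diam c\le L\quad\text{and}\quad
\dist\big(c,\,(S\setminus c)\cup(\R^2\setminus\Omega)\big)>L'/20 .
\]
Its root $x_c$ is its first point in lexicographic order. The contraction $\bar n$
of $n\in\A^S$ is defined by $\bar n_{x_c}:=\sum_{x\in c}\tau_{x-x_c}n_x$ at the root
of each cluster $c$, by $\bar n_x:=0$ at its other points, and by $\bar n_x:=n_x$ if
$x$ lies in no cluster.
\end{Definition}

A cluster containing $x$ must equal $S\cap B(x,L)$, so distinct clusters are disjoint.

\begin{Theorem}\label{thm:subband}
There is an absolute constant $C_1$ such that, if $\lambda:=\ln(L'/L)>C_1^2$, then
for all $S\subset\Lambda$ and $n\in\A^S$,
\begin{equation}\label{eq:subband}
\En_L(n)\ge\Big(1-\frac{C_1}\lambda\Big)\En_{L'}(\bar n)
+\frac{\lambda-C_1\sqrt\lambda}{8\pi}\sum_c|\bar n_{x_c}|^2,
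\end{equation}
where the sum runs over the $(L,L')$-clusters of $S$.
\end{Theorem}
\begin{proof}
Let $R:=L'/\lambda$ and $B_c:=B(x_c,R)$. For $\lambda>40$ these discs are disjoint
and contained in $\Omega$, we have $S\cap B_c=c$, and $R>5L$. Fix $f\in\V_{L'}$ and,
for each cluster, a vector $p_c=(\alpha_c,a_c)\in\R^3$. We build from these a test
function in $\V_L$. With $M_c:=\|\nabla^2f\|_{L^\infty(B_c)}$, property (c) gives
\begin{equation}\label{eq:Mc}
\sum_cM_c^2\le C\|f\|^2/L'^2 .
\end{equation}

We first make $f$ affine near each cluster. Let $T_c$ be the first-order Taylor
polynomial of $f$ at $x_c$. Let $u_c\in\V_L$ have the nodal data of $T_c-f$ at the
nodes in $B(x_c,3L)$ and zero data at all other nodes. By (a), $f+u_c=T_c$ near
$B(x_c,L)$, the support of $u_c$ lies in $B(x_c,5L)$, and $\|u_c\|\le CLM_c$. By
\eqref{eq:Mc}, $u:=\sum_cu_c$ satisfies $\|u\|\le C(L/L')\|f\|\le C\|f\|/\lambda$.

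Next let $w_c$ be given by Lemma \ref{lem:log} for
$P_c=\alpha_c+a_c\cdot(x-x_c)$ and $\mu=\lambda-\ln(4\lambda)$. It is supported in
$B_c$. For large $\lambda$ the sum $w:=\sum_cw_c$ satisfies
\[
\|w\|^2\le\kappa\sum_c|p_c|^2,\qquad\kappa:=\frac{4\pi}{\lambda-C\sqrt\lambda}.
\]
It is almost orthogonal to $f$: by \eqref{eq:Mc},
$|(f,w)|\le\sum_c\sqrt\pi RM_c\|w_c\|\le C\|f\|\|w\|/\lambda$. Therefore
$F:=f+u+w\in\V_L$ satisfies
\[
\|F\|^2\le A\Big(\|f\|^2+\kappa\sum_c|p_c|^2\Big),\qquad A:=1+C/\lambda .
\]
Near a cluster $c$, $F$ is the affine function $T_c+P_c$. Near the other points of
$S$, $F=f$. Hence
$\langle n,F\rangle=\langle\bar n,f\rangle+\sum_c\bar n_{x_c}\cdot p_c$. Inserting
$F$ in \eqref{eq:EL} and maximizing over $f$ and the $p_c$ gives
\[
\En_L(n)\ge\frac1A\Big(\En_{L'}(\bar n)+\frac1{2\kappa}\sum_c|\bar n_{x_c}|^2\Big),
\]
which implies \eqref{eq:subband} for $C_1$ large enough.
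\end{proof}

\section{Multiresolution elimination of the defects}\label{sec:multi}

Throughout this section $K>16\pi$ and $2<\theta<K/(8\pi)$ are fixed.

\subsection{Hierarchy of scales and of nested random sets}

Choose $\theta<\theta_1<\theta_2<K/(8\pi)$. Since $\theta_1>2$ there is $\sigma>0$
such that
\begin{equation}\label{eq:sigma}
(1+\sigma)\theta\le\theta_1,\qquad(1+\sigma)(2+\theta_1)<2\theta_1 .
\end{equation}
Given an integer $j_0$, set $j_{k+1}:=\lfloor(1+\sigma)j_k\rfloor$ and
\[
L_k:=2^{j_k},\qquad\lambda_k:=\ln\frac{L_{k+1}}{L_k},\qquad
K_0:=K,\qquad K_{k+1}:=K_k\Big(1-\frac{C_1}{\lambda_k}\Big).
\]
Then $L_{k+1}\le L_k^{1+\sigma}$. If $j_0\ge2/\sigma$, then
$\lambda_k\ge\frac{\sigma\ln2}2(1+\frac\sigma2)^kj_0$. So $\sum_k1/\lambda_k\to0$
and $\inf_kK_k\to K$ as $j_0\to\infty$. We can therefore fix $j_0$, depending only
on $K$ and $\theta$, so that for all $k\ge0$ we have $\lambda_k>\max(C_1^2,40)$ and
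\begin{gather}
K_k\,\frac{\lambda_k-C_1\sqrt{\lambda_k}}{8\pi}\ge1+\theta_2\lambda_k,
\label{eq:cond1}\\
C_0e^{-(\theta_2-\theta_1)\lambda_k}\le\frac12,\qquad
L_{k+1}^{2+\theta_1}L_k^{-2\theta_1}\le\frac12.\label{eq:cond2}
\end{gather}
Finally let $J$ be so large that
\begin{equation}\label{eq:z}
\varepsilon:=C_0e^{1-J}L_0^{\theta_1}\le1 .
\end{equation}

\begin{Construction}\label{cons:sets}
Attach to each $x\in\Lambda$ an initial coin, with success probability $C_0e^{1-J}$,
and for each $k\ge0$ a level $k$ coin, with success probability
$C_0e^{-\theta_2\lambda_k}$. All coins are independent. Let $S_0$ be the set of
sites whose initial coin succeeds. Given $S_k$, let $D_k$ be the set of points that
belong to an $(L_k,L_{k+1})$-cluster of $S_k$ and are not its root. For $x\in D_k$
write $r(x)$ for that root, and say that $x$ is merged into $r(x)$. Obtain $S_{k+1}$
from $S_k$ by removing (1) the points of $D_k$ and (2) the roots whose level $k$
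coin fails.
\end{Construction}

The sets $S_k$ decrease, so each site is merged at most once.

\subsection{A supermartingale across subbands}

Let $g_x:\A\to\R$, $x\in\Lambda$, be additive maps and let $g(n):=\sum_xg_x(n_x)$.
Define
\begin{equation}
g_{x,y}:=g_x-g_y\circ\tau_{x-y}.
\end{equation}
This is the phase of a charge at $x$ together with the charge at $y$ that
neutralizes it. Fix a basis of $\A$. For an additive $\gamma:\A\to\R$ let $[\gamma]$
be the largest value of $\dist(\gamma(m),2\pi\Z)$ over the basis vectors $m$. This
quantity satisfies the triangle inequality. The function
$\chi(\gamma):=\Phi_\gamma(\A,|\cdot|^2)$ is smooth, even and positive on the
compact torus of characters of $\A$, and $\chi(0)=1$. Hence
\begin{equation}\label{eq:chi}
\chi(\gamma)\ge e^{-C[\gamma]^2}.
\end{equation}
Let $H_k(n):=|n|^2+K_k\En_{L_k}(n)$.

\begin{Theorem}\label{thm:super}
The sequence
\[
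X_k:=\Phi_g(\A^{S_k},H_k)\prod_{j<k}\ \prod_{x\in D_j}\chi(g_{x,r(x)})
\]
is a supermartingale for the filtration generated by the sets $S_k$.
\end{Theorem}
\begin{proof}
Condition on $S_0,\ldots,S_k$. Let $T$ be the set of roots at level $k$ and let
$\bar S:=S_k\setminus D_k$. The map $n\mapsto(\bar n,(n_x)_{x\in D_k})$ is an
isomorphism from $\A^{S_k}$ onto $\A^{\bar S}\times\A^{D_k}$, and
\[
g(n)=g(\bar n)+\sum_{x\in D_k}g_{x,r(x)}(n_x).
\]
In $H_k(n)$ we drop the terms $|n_x|^2$ with $x\in T$. Then Theorem
\ref{thm:subband} and \eqref{eq:cond1} give
\[
H_k(n)\ge H_{k+1}(\bar n)+\theta_2\lambda_k\sum_{x\in T}|\bar n_x|^2
+\sum_{x\in D_k}|n_x|^2 .
\]
For the form on the right, $\bar n$ and the variables $n_x$, $x\in D_k$, are
independent. By Theorem \ref{thm:mono}(2),
\[
\Phi_g(\A^{S_k},H_k)\ge
\Phi_g\Big(\A^{\bar S},\,H_{k+1}+\theta_2\lambda_k\sum_{x\in T}|n_x|^2\Big)
\prod_{x\in D_k}\chi(g_{x,r(x)}).
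\]
By Theorem \ref{thm:dilute}, the first factor is at least the average of
$\Phi_g(\A^{S_{k+1}},H_{k+1})$ over the level $k$ coins.
\end{proof}

\subsection{Propagation of sparsity across scales}

Let $d_x:=\max(1,\dist(x,\R^2\setminus\Omega))$. Fix $q$ such that $L_q>d_x$ for all
$x\in\Lambda$.

\begin{Theorem}\label{thm:sparse}
For distinct $x,y\in\Lambda$,
\begin{equation}
\P[x\text{ is merged into }y]\le\varepsilon^2|x-y|^{-2\theta},\qquad
\P[x\in S_q]\le\varepsilon\,d_x^{-\theta}.
\end{equation}
\end{Theorem}
\begin{proof}
The proof rests on a one-site estimate.
\begin{Lemma}\label{lem:pk}
(1) The events $\{x\in S_k\}$ and $\{y\in S_k\}$ are independent if $|x-y|>L_k/2$.
(2) If $d_x\ge L_k$, then $\P[x\in S_k]\le p_k:=\varepsilon L_k^{-\theta_1}$.
\end{Lemma}
\begin{proof}
We claim that $\{x\in S_k\}$ is determined by the initial coins and the coins of
level less than $k$ located in $B(x,L_k/4)$. This is clear for $k=0$. Whether $x$
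lies in a cluster of $S_k$, and whether it is the root, is determined by
$S_k\cap B(x,L_k+L_{k+1}/20)$. Since $L_k+L_{k+1}/20+L_k/4\le L_{k+1}/4$, the claim
follows by induction. It implies (1).

For $k=0$, (2) holds for every $x$ by \eqref{eq:z}. Assume (2) at level $k$ and let
$d_x\ge L_{k+1}$. If $x\in S_{k+1}$, then $x\in S_k$, and either its level $k$ coin
succeeds or it lies in no cluster. In the second case consider
$S_k\cap B(x,L_k/2)$. This set has diameter at most $L_k$ and is at distance more
than $L_{k+1}/20$ from $\R^2\setminus\Omega$, yet it is not a cluster. So there is
$y\in S_k$ with
\[
L_k/2<|x-y|\le L_k/2+L_{k+1}/20 .
\]
There are at most $L_{k+1}^2$ possible sites $y$, and all satisfy $d_y\ge L_k$. By
(1), \eqref{eq:cond2} and $\varepsilon\le1$,
\[
\P[x\in S_{k+1}]\le C_0e^{-\theta_2\lambda_k}p_k+L_{k+1}^2p_k^2
\le\tfrac12p_{k+1}+\tfrac12p_{k+1}.\qedhere
\]
\end{proof}

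If $|x-y|\le L_0$, the first probability in the theorem is at most
$\P[x,y\in S_0]=p_0^2\le\varepsilon^2|x-y|^{-2\theta}$. Otherwise let
$L_i<|x-y|\le L_{i+1}$. A merge can only occur at a level $k\ge i+1$. It requires
$x,y\in S_k\subset S_i$ and $d_x,d_y>L_{k+1}/20\ge L_i$. By Lemma \ref{lem:pk} its
probability is at most $p_i^2$. This suffices, because \eqref{eq:sigma} gives
$p_i\le\varepsilon L_{i+1}^{-\theta}$.

Similarly, if $d_x<L_0$, then $\P[x\in S_q]\le p_0\le\varepsilon d_x^{-\theta}$. If
$L_i\le d_x<L_{i+1}$, then $i<q$ and
$\P[x\in S_q]\le p_i\le\varepsilon d_x^{-\theta}$.
\end{proof}

\subsection{The binding inequality}

\begin{Theorem}\label{thm:main}
Let $K>16\pi$ and $2<\theta<K/(8\pi)$. There are $J_0$ and $C$, depending only on
$K$ and $\theta$, with the following property. Let $J\ge J_0$, let $\Gamma$ be a
subgroup of $\A^\Lambda$ and let $H$ be a quadratic form such that
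\begin{equation}\label{eq:hyp}
H(n)\ge J|n|^2+K\En_1(n)\quad\text{for all }n\in\Gamma .
\end{equation}
Then, for all additive maps $g_x:\A\to\R$,
\begin{equation}\label{eq:main}
-\ln\Phi_g(\Gamma,H)\le Ce^{-2J}\sum_{x\ne y\in\Lambda}
\frac{[g_{x,y}]^2}{|x-y|^{2\theta}}
+Ce^{-J}\sum_{x\in\Lambda}\frac{[g_x]^2}{d_x^{\theta}} .
\end{equation}
\end{Theorem}
\begin{proof}
Choose $J_0$ so that \eqref{eq:z} holds. Since $\En_1\ge\En_{L_0}$, Theorem
\ref{thm:mono}(2) gives $\Phi_g(\Gamma,H)\ge\Phi_g(\A^\Lambda,H_0+(J-1)|n|^2)$. By
Theorem \ref{thm:dilute} this is at least $\E[X_0]$, and $\E[X_0]\ge\E[X_q]$ by
Theorem \ref{thm:super}. Since $H_q\ge|n|^2$, Theorem \ref{thm:mono}(2) also gives
$\Phi_g(\A^{S_q},H_q)\ge\prod_{x\in S_q}\chi(g_x)$. By Jensen's inequality and
\eqref{eq:chi},
\[
-\ln\Phi_g(\Gamma,H)\le\E[-\ln X_q]\le
C\sum_{x\ne y}\P[x\text{ is merged into }y]\,[g_{x,y}]^2
+C\sum_x\P[x\in S_q]\,[g_x]^2 .
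\]
Theorem \ref{thm:sparse} and $\varepsilon\le Ce^{-J}$ give \eqref{eq:main}.
\end{proof}

\section{The solid phase and the rough phase}\label{sec:appl}

\subsection{Rigidity, orientational order and positional order}

In linear elasticity the local rotation and the displacement are each the sum of a
Gaussian phonon field and an independent field produced by the dislocations
\cite{NH}. The phonons alone leave long-range orientational order and algebraic
positional order, so the question concerns the dislocation fields. Up to sign
conventions these are
\begin{equation}
\omega(z)=\frac1{2\pi}\sum_x\frac{b_x\cdot(z-x)}{|z-x|^2},\qquad
u(z)=\sum_xU^{b_x}(z-x)\in\R^2/\LL ,
\end{equation}
where $U^b:\R^2\setminus\{0\}\to\R^2/\LL$ is the displacement field of a single
dislocation. We only use that $U^b$ is smooth, is additive in $b\in\LL$, and has a
gradient homogeneous of degree $-1$. The points $z,z'$ below are at distance at
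least $1/4$ from $\LL$.

\begin{Theorem}\label{thm:solid}
Let $K>16\pi$. There are $J_1$ and $C$, depending only on $K$ and $\rho$, such that
for $J\ge J_1$, every finite $\Lambda\subset\LL$ and all additive maps
$g_x:\LL\to\R$, $x\in\LL$, the gas \eqref{eq:gas} satisfies
\begin{equation}\label{eq:solid}
\E\Big[\cos\sum_xg_x(b_x)\Big]\ge
\exp\Big(-Ce^{-2J}\sum_{x\in\LL}\sum_{i=1,2}[g_{x+e_i}-g_x]^2\Big).
\end{equation}
In particular:
\begin{itemize}
\item[(1)] The estimate \eqref{eq:intro1} holds.
\item[(2)] $\E[\omega(z)^2]\le Ce^{-2J}$. Hence
$\E[\cos k(\omega(z)-\omega(z'))]\ge1-Ck^2e^{-2J}$ for all $z,z'$ and $k$.
\item[(3)] If $Q\cdot\LL\subset2\pi\Z$, then
$\E[\cos Q\cdot(u(z)-u(z'))]\ge(2+|z-z'|)^{-C'e^{-2J}}$, where $C'$ also depends on
$Q$ and $U$.
\end{itemize}
\end{Theorem}
\begin{proof}
Take $\A=\{0\}\times\LL^\perp$ and identify $b$ with $n=(0,b_x^\perp)_x$. Let
$\Gamma$ be the group of configurations with $\sum_xb_x=0$, and let $\Omega$ be a
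disc containing $\Lambda$. Write $H(b)=J|b|^2+\frac K2I(b)$. For $f\in\V_1$,
Plancherel's identity gives
\[
\Big|\sum_xb_x^\perp\cdot\nabla(\rho*f)(x)\Big|\le I(b)^{1/2}\|f\|.
\]
Property (c) gives $\sum_x|\nabla(\rho*f)(x)-\nabla f(x)|^2\le C\|f\|^2$. Hence
$\En_1(n)\le\frac12(I(b)^{1/2}+C|b|)^2$. Fix $16\pi<K'<K$. By Young's inequality
there is $C_2$, depending only on $K$ and $K'$, such that
\[
H(b)\ge(J-C_2)|n|^2+K'\En_1(n).
\]
We apply Theorem \ref{thm:main} with $K'$, $J-C_2$ and some $\theta>2$, and let
$\Omega$ increase to $\R^2$. The last term of \eqref{eq:main} tends to zero because
$\Lambda$ is fixed.

Here $\tau_z$ is the identity, so $g_{x,y}=g_x-g_y$. For each $z\in\LL$ choose a
path from $0$ to $z$ with at most $C|z|$ steps $\pm e_i$. The triangle and
Cauchy--Schwarz inequalities along its translates give
\[
\sum_{y\in\LL}[g_{y+z}-g_y]^2\le C|z|^2\sum_{x,i}[g_{x+e_i}-g_x]^2 .
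\]
Since $\sum_{z\ne0}|z|^{2-2\theta}<\infty$, this proves \eqref{eq:solid}.

For (1), take $g_x(b)=t\,b\cdot h(x)$ and let $t\to0$. For (2), apply (1) to
$h(x)=(z-x)/(2\pi|z-x|^2)$, whose increments are bounded by $C(1+|x-z|)^{-2}$. For
(3), let $g_x$ be an additive real lift of $b\mapsto Q\cdot(U^b(z-x)-U^b(z'-x))$.
Then
\[
[g_{x+e_i}-g_x]\le\frac {C'}{1+|x-z|}+\frac {C'}{1+|x-z'|}
\]
for all $x$. For $|x-z|\ge2|z-z'|+4$ the same quantity is at most
$C'|z-z'|/|x-z|^2$. The sum in \eqref{eq:solid} is therefore at most
$C'\ln(2+|z-z'|)$.
\end{proof}

\begin{Remark}
An applied stress with Airy function $f$ couples to the gas through
$Y=\sum_xb_x^\perp\cdot\nabla(\rho*f)(x)$. In linear response the gas replaces $K$ by
$K(1-K\E[Y^2]/\|f\|^2)$. By \eqref{eq:intro1} this effective modulus is at least
$K(1-Ce^{-2J})$, uniformly in $f$ and $\Lambda$.
\end{Remark}

\begin{Remark}
The threshold in \eqref{eq:intro1} is sharp. Suppose \eqref{eq:intro1} holds for all
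$\Lambda$ and all large $J$. Multiply it by $e^{2J}$ and let $J\to\infty$ at fixed
$\Lambda$. Keeping only pairs of dislocations $\pm e_1$, and letting $\Lambda$
increase to $\LL$, we obtain for every finitely supported scalar $h$
\[
\sum_{x\ne y}|x-y|^{-K/4\pi}(h(x)-h(y))^2\le C\sum_{x,i}(h(x+e_i)-h(x))^2 .
\]
Testing with dilations of a smooth bump forces $\sum_{z\ne0}|z|^{2-K/4\pi}<\infty$,
that is, $K>16\pi$. This does not prove that the crystal melts for $K\le16\pi$.
\end{Remark}

\subsection{The Laplacian roughening transition}

\begin{Theorem}\label{thm:rough}
There are absolute constants $\beta_0,c>0$ such that the model \eqref{eq:rough}
satisfies \eqref{eq:intro2} whenever $\beta\le\beta_0$ and $\Lambda=\LL\cap\Omega$
with $\Omega$ bounded, open and convex. In particular the covariance matrix of
$\varphi$ lies between $(1-e^{-c/\beta})G_\Lambda/\beta$ and $G_\Lambda/\beta$.
\end{Theorem}
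\begin{proof}
We write $|\cdot|_2$ for the norm of $\ell^2(\LL)$. Let $w:=G_\Lambda f/\beta$,
extended by zero. Completing the square and applying Poisson summation gives
\begin{equation}\label{eq:poisson}
\E[e^{f\cdot\varphi}]=e^{f\cdot G_\Lambda f/(2\beta)}\,
\frac{\sum_{s\in\Z^\Lambda}e^{-H(s)}\cos(2\pi s\cdot w)}
{\sum_{s\in\Z^\Lambda}e^{-H(s)}},
\qquad H(s):=\frac{2\pi^2}\beta\,s\cdot G_\Lambda s .
\end{equation}
The ratio is at most $1$, which is the upper bound in \eqref{eq:intro2}.

For the lower bound take $\A=\Z\times\LL$ and $\Gamma=(\Z\times\{0\})^\Lambda$. We
first check \eqref{eq:hyp}. We have
$\frac12s\cdot G_\Lambda s=\sup_F(s\cdot F-\frac12|\Delta_\LL F|_2^2)$, where $F$
runs over the functions on $\LL$ that vanish outside $\Lambda$. The restriction of
any $F\in\V_1$ is such a function. Since $\Delta_\LL$ annihilates affine functions,
property (c) gives
\begin{equation}\label{eq:disc}
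|\Delta_\LL F|_2^2\le C\|F\|^2\quad\text{for }F\in\V_1 .
\end{equation}
Hence $s\cdot G_\Lambda s\ge\En_1(s)/C$. Also $s\cdot G_\Lambda s\ge|s|^2/C$,
because $\Delta_\LL$ is bounded. Thus $H\ge\frac{c_1}\beta(|s|^2+\En_1(s))$ for an
absolute $c_1>0$. For small $\beta$, Theorem \ref{thm:main} applies with $K=64\pi$,
$\theta=7$ and $J=c_1/\beta$.

Write $\nabla_iw(x)=w(x+e_i)-w(x)$ and define, for all $x\in\LL$,
\[
g_x(s,v_1e_1+v_2e_2):=2\pi\big(s\,w(x)+v_1\nabla_1w(x)+v_2\nabla_2w(x)\big).
\]
The ratio in \eqref{eq:poisson} is $\Phi_g(\Gamma,H)$. By convexity, for each
$x\in\Lambda$ there is $y\in\LL$ with $|x-y|\le Cd_x$ and
$y,y+e_1,y+e_2\notin\Omega$. For this $y$ we have $g_y=0$ and $g_{x,y}=g_x$. So
\eqref{eq:main} implies
\begin{equation}\label{eq:seven}
-\ln\Phi_g(\Gamma,H)\le Ce^{-c_1/\beta}\sum_{z\in\LL\setminus\{0\}}|z|^{-7}
\sum_{y\in\LL}[g_{y+z,y}]^2 .
\end{equation}

Let $P_y$ be the affine function that agrees with $w$ at $y$, $y+e_1$ and $y+e_2$.
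The three coefficients of $g_{x,y}/(2\pi)$ are $(w-P_y)(x)$ and
$\nabla_i(w-P_y)(x)$, $i=1,2$. They vanish at $x=y$. Join $y$ to $y+z$ by the
translate of a fixed path with at most $C|z|$ steps $\pm e_i$. Summing twice along
this path gives
\[
[g_{y+z,y}]\le C|z|\sum_{x\in\text{path}}\ \sum_{i,j}|\nabla_i\nabla_jw(x)|.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_y[g_{y+z,y}]^2\le C|z|^4\sum_{i,j}|\nabla_i\nabla_jw|_2^2
\le C|z|^4|\Delta_\LL w|_2^2,
\]
where the last step compares Fourier multipliers. Now
$\sum_{z\neq0}|z|^{-3}<\infty$ and
$|\Delta_\LL w|_2^2=f\cdot G_\Lambda f/\beta^2$. The right side of \eqref{eq:seven}
is therefore at most $C\beta^{-2}e^{-c_1/\beta}f\cdot G_\Lambda f$. This proves
\eqref{eq:intro2} with $c=c_1/2$ for small $\beta$. Replacing $f$ by $tf$ and
letting $t\to0$ gives the bounds on the covariance.
\end{proof}

\begin{Corollary}
Let $\Lambda$ be the set of lattice points in the open disc of radius $N$ centered
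at the origin. (1) For $\beta\le\beta_0$ and large $N$,
\[
\Var\varphi(0)\ge cN^2/\beta,\qquad\Var\nabla_1\varphi(0)\ge c\ln N/\beta .
\]
(2) For large $\beta$, $\Var\nabla_1\varphi(0)$ is bounded uniformly in $N$.
Consequently there is $\beta_c\in(0,\infty)$ such that the variance of the slope is
unbounded in $N$ for $\beta<\beta_c$ and bounded for $\beta>\beta_c$.
\end{Corollary}
\begin{proof}
For (1) we use Theorem \ref{thm:rough} and
$f\cdot G_\Lambda f\ge(f\cdot F)^2/|\Delta_\LL F|_2^2$. For $f=\delta_0$ take a
smooth bump of height $1$ and width $N$, for which $|\Delta_\LL F|_2^2\le CN^{-2}$.
For $f=\delta_{e_1}-\delta_0$ take the function of Lemma \ref{lem:log} with $L=1$,
$P(x)=e_1\cdot x$ and $\mu=\ln(N/5)$, and apply \eqref{eq:disc}.

For (2), identify $\LL$ with $\Z^2$ through $e_1,e_2$. The map
$\varphi\mapsto(\nabla_1\varphi,\nabla_2\varphi)$ embeds $\Z^\Lambda$ in the group
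of pairs of integer-valued functions vanishing outside a large box. Moreover
$|\Delta_\LL\varphi|_2^2\ge c\sum_{i,j}|\nabla_j\nabla_i\varphi|_2^2$. By Theorem
\ref{thm:mono}(2), expanded to second order in $g$, $\Var\nabla_1\varphi(0)$ is at
most the variance at the origin of the integer-valued Gaussian free field in that
box, with zero boundary values and inverse temperature $c\beta$. For large $\beta$
this variance is bounded uniformly in the box, by the classical Peierls estimate
\cite{BW}. Finally, Theorem \ref{thm:mono}(2) shows that variances are nonincreasing
in $\beta$, which gives the existence of $\beta_c$.
\end{proof}

\end{document}
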